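\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\dd}{\,\mathrm{d}}
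\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\renewcommand{\tilde}{\widetilde}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title[Moments down to the convexity barrier]{Moments of Rankin--Selberg $L$-functions down to the convexity barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate, with a power saving, the second moment of $L(1/2,\Pi\otimes\pi)$, where $\pi$ is cuspidal on $\GL(n)$ and $\Pi$ runs over automorphic representations of $\GL(n+1)$ of a prescribed local type at the primes dividing a growing level. Our largest families are those of Jana and Nunes, whose size is the conductor of $\Pi\otimes\pi$. Our smallest have the square root of that size, which is the convexity barrier. They include the cusp forms with one given Carayol supercuspidal component, of any depth and in any residue characteristic. The representation $\pi$ need not be tempered or unramified, and it may vary with the level.
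\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{Motivation}

The smaller a family of $L$-functions is, the more its moments say about its members. In this paper we ask how far one can shrink the family in the second moment of $\GL(n+1)\times\GL(n)$ central values and still obtain an asymptotic formula.

\subsection{The size of the family}

Let $\pi$ be a fixed cuspidal representation of $\GL(n)$ with trivial central character, everywhere tempered and unramified. Jana and Nunes \cite[Theorem 1]{JN} evaluate the second moment of $L(1/2,\Pi\otimes\pi)$ over the generic representations $\Pi$ of $\PGL(n+1)$ whose conductor divides an ideal $\q$. Yang \cite[Theorem B]{Y1} independently found the leading term, without temperedness. This family has size about $N(\q)^n$, which is also the conductor $C$ of a typical $\Pi\otimes\pi$.

The convexity bound reads $|L(1/2,\Pi\otimes\pi)|^2\ll C^{1/2+\epsilon}$. The family could therefore shrink to size $C^{1/2}$ before the expected size of the moment would force a subconvex bound for each member. We call this size the \emph{convexity barrier}.

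\subsection{Prescribing the local type}

At a ramified place, the natural way to shrink the family is to prescribe more about $\Pi_v$ than its conductor. In the extreme case one asks that $\Pi_v$ be a given supercuspidal representation $\sigma$. The size of the family is then the formal degree of $\sigma$, which is comparable with $C^{1/2}$ if, for instance, $\sigma$ has depth zero. We prove one asymptotic formula that covers this case, the case of \cite{JN}, and a scale of families in between.

\section{Main results}\label{sec:main}

Let $F$ be a number field of absolute discriminant $\Delta$, and let $n\ge2$. Fix a finite set $S$ of places containing the archimedean ones. Let $\q=\prod\p_v^{k_v}$ be an integral ideal prime to $S$, and put $T:=S\cup\{v\mid\q\}$. Let $\omega$ be a unitary Hecke character and $\pi$ a unitary cuspidal representation of $\GL_n(\A)$, both unramified outside $T$. We study
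\begin{equation}\label{def-moment}
\M(\pi;\Hc):=\int_{\gen}\frac{|L^T(1/2,\Pi\otimes\pi)|^2}{\ell^T(\Pi)}\Hc(\Pi)\dd\Pi .
\end{equation}
The integral is over the generic automorphic representations of $\GL_{n+1}(\A)$ that have central character $\omega$ and are unramified outside $T$, and $\ell^T(\Pi)$ is the usual harmonic weight; see \S\ref{sec:periods}.

At each $v\mid\q$ we prescribe an irreducible unitary representation $\rho=\rho_v$, with central character $\omega_v$, of an open subgroup $\fK\subset\GL_{n+1}(F_v)$ that is compact modulo the centre $Z$. We write $\Fc(\rho)$ for the set of irreducible generic representations containing $\rho$. We allow two kinds of data. Put $k=k_v$.

\smallskip
\emph{Hecke type.} Here $\fK=ZK_0(\p^k)$ and $\rho(g)=\omega_v(g_{n+1,n+1})$. The family $\Fc(\rho)$ consists of the representations of conductor dividing $\p^k$. We call $\pi_v$ \emph{compatible} if it is unramified.

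\smallskip
\emph{Howe type.} Choose real numbers $0\le r_1\le\dots\le r_{n+1}$ with $\lfloor r_{n+1}\rfloor+1=k$. Put $x_1:=0$ and $x_{i+1}:=x_i+r_i+1$, and give the $(i,j)$ entry of a matrix $X$ the depth $v(X_{ij})+x_j-x_i$. For $m\le n+1$ define an order in $\mathrm{Mat}_m(F_v)$ and a two-sided ideal in its radical by
\[
\fA_m:=\{X:\dep X_{ij}\ge\max(0,r_i-r_j)\},\qquad \fJ_m:=\{X:\dep X_{ij}>r_i\}.
\]
Let $N_m$ be the upper unipotent subgroup, and put
\[
\Kc_m:=\fA_m^\times,\qquad J_m:=(N_m\cap\Kc_m)(1+\fJ_m).
\]
The unramified generic character $\psi$ of $N_m$ defines a character $\psi$ of $J_m$ that is trivial on $1+\fJ_m$. A non-zero vector on which $J_m$ acts by $\psi$ is a \emph{Howe vector}. We take $\fK=Z\Kc_{n+1}$; if all $r_i$ are equal we also allow $\fK$ to be the normalizer of $\fA_{n+1}$. The only condition on $\rho$ is that it has a Howe vector. We call $\pi_v$ \emph{compatible} if either
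\begin{itemize}
\item[(a)] $\pi_v$ is a principal series $\chi_1\boxplus\dots\boxplus\chi_n$ with $\chi_i$ trivial on $1+\p^{\lfloor r_i\rfloor+1}$, or
\item[(b)] all $r_i$ equal $k-1$, and $\pi_v$ has a non-zero vector fixed by the principal congruence subgroup $K(\p^k)$.
\end{itemize}
In particular, an unramified $\pi_v$ is compatible with every datum.

\smallskip
Let $\mu=\prod_{v\in T}\mu_v$ be the Plancherel measure on the tempered representations with central character $\omega_T$, normalized as in \S\ref{sec:plancherel}. Define the logarithmic conductor $\Cc$ and the numbers $R,R_0$ by
\begin{gather*}
\Cc(\Pi):=n(n+1)\log\Delta-\sum_{v\in T}\frac{\gamma_v'}{\gamma_v}(1/2,\Pi_v\otimes\pi_v),\\
L^T(1+s,\pi\otimes\tilde\pi)=R/s+R_0+O(s).
\end{gather*}
In \S\ref{sec:choices} we attach a weight $\Hc=\prod_{v\in T}\Hc_v$ to the data $\rho_v$, a test function $f_S$ and a vector $W_S\in\pi_S$. The size of the family is measured by $\m:=\int\Hc_\q\dd\mu_\q$.

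\begin{thm}\label{thm-main}
Suppose that $\pi_v$ is compatible at every $v\mid\q$. The weights $\Hc$ are non-negative, and for $v\mid\q$:
\begin{itemize}
\item $\Hc_v$ vanishes outside $\Fc(\rho_v)$;
\item at a place of Howe type, $\Hc_v=1$ on $\Fc(\rho_v)$;
\item at a place of Hecke type, $\Hc_v$ is the weight of \cite{JN}, with the Euler factors at $v$ absorbed into it.
\end{itemize}
There are $c=c(F,n)>0$ and $\delta=\delta(n)>0$ such that
\begin{equation}\label{main-formula}
\M(\pi;\Hc)=c\int\Hc(\Pi)\bigl(R\,\Cc(\Pi)+2R_0\bigr)\dd\mu(\Pi)+O\bigl(\m N(\q)^{-\delta}\bigr).
\end{equation}
One may take any $\delta<1/4$ under the condition
\begin{equation}\label{cond-E}
\text{the test function annihilates }\Pi_w:=\tilde\pi|\det|^w\boxplus\omega\omega_\pi|\cdot|^{-nw}\text{ for all }w\in i\Rr.\tag{E}
\end{equation}
If \eqref{cond-E} holds and every $v\mid\q$ is of Hecke type, then one may take any $\delta>0$. The implied constant depends only on $F$, $n$, $\delta$ and the data $\pi_S,W_S,f_S$.

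If $\pi$ is fixed and unramified at $\q$, and $\int\Hc_S\dd\mu_S>0$, then the main term is $\gg_\epsilon\m N(\q)^{-\epsilon}$ for large $N(\q)$.
\end{thm}

The main term has the shape predicted by the recipe of \cite{CFKRS}. It becomes completely explicit for a single supercuspidal representation. We say that a supercuspidal representation of $\GL_{n+1}(F_v)$ is \emph{Carayol} if it has depth zero, or contains a simple stratum $[\fA,j,j-1,\theta]$ in which $\theta$ generates a field of degree $n+1$; see \cite{Car,BK}. Simple supercuspidals are examples. If $n+1$ is prime, every supercuspidal representation is a twist of a Carayol one \cite{Car}.

\begin{thm}\label{thm-sc}
For $v\mid\q$ let $\sigma_v$ be a Carayol representation with central character $\omega_v$ and depth $r_v$, where $k_v=\lfloor r_v\rfloor+1$. Suppose that $\pi_v$ is unramified or, more generally, compatible with $(r_v,\dots,r_v)$. Put $\sigma:=\otimes_{v\mid\q}\sigma_v$, let $d(\sigma)$ be its formal degree, and let
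\[
D(\sigma):=d(\sigma)\,\frac{\zeta_\q(1)\cdots\zeta_\q(n+1)}{L_\q(1,\sigma\otimes\tilde\sigma)}.
\]
Then, summing over cuspidal $\Pi$ with central character $\omega$ that are unramified outside $T$,
\begin{multline*}
\sum_{\Pi_\q\cong\sigma}\frac{|L^S(1/2,\Pi\otimes\pi)|^2}{L^S(1,\Pi,\Ad)}\Hc_S(\Pi_S)\\
=D(\sigma)\Bigl(A_S\bigl(R\log C(\sigma\otimes\pi_\q)+2R_0\bigr)+B_SR+O_\epsilon\bigl(N(\q)^{-1/4+\epsilon}\bigr)\Bigr).
\end{multline*}
Here $C(\cdot)$ is the norm of the conductor. The constants $A_S,B_S$ depend only on $F$, $n$ and the data at $S$, and $A_S$ is a positive multiple of $\int\Hc_S\dd\mu_S$.
\end{thm}

\begin{rmk}
If $r_v$ is an integer and $p=N(\p_v)$, then $d(\sigma_v)=p^{r_vn(n+1)/2}\prod_{i\le n}(p^i-1)$ and $L(1,\sigma_v\otimes\tilde\sigma_v)=\zeta_v(n+1)$. For integral depths and unramified $\pi_\q$ we therefore have
\[
D(\sigma)=N(\q)^{n(n+1)/2}=C(\sigma\otimes\pi_\q)^{1/2}.
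\]
So Theorem \ref{thm-sc} gives a power saving exactly at the convexity barrier. The ideal $\q$ may be a prime, a high prime power, or anything else.
\end{rmk}

\begin{rmk}
For $r_1=\dots=r_{n+1}=k-1$, the sets $\Fc(\rho)$ partition the generic representations with a $K(\p^k)$-fixed vector (Lemma \ref{lem-exhaust}). Thus every generic unitary representation lies in one of our families. Unequal $r_i$ give intermediate families; see \eqref{size}.
\end{rmk}

\begin{rmk}
Condition \eqref{cond-E} holds if, for some $v\mid\q$, no $\Pi_{w,v}$ lies in $\Fc(\rho_v)$. It can always be arranged by applying a central differential operator to $f_\infty$, since the infinitesimal characters of the $\Pi_w$ lie on a line.
\end{rmk}

\begin{rmk}
Some natural statements remain unproved here. We do not isolate supercuspidals that are not Carayol; their families can lie far below the convexity barrier. We do not claim that the exponent $1/4$ is optimal. When \eqref{cond-E} fails we do not recover the secondary terms of \cite{JN}, and we do not treat the archimedean aspect.
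\end{rmk}

\subsection{Comparison with other work}

\begin{enumerate}
\item The closest results are those of \cite{JN,Y1}, in which every place is of Hecke type. We use the same relative trace formula, and the main terms come from the same orbits. There the congruence condition removes the other orbits or makes them negligible. For a short family it does not, and the trivial bound for them is as large as the main term.
\item Short families appear in the subconvexity results of Nelson \cite{N1,N2}, Marshall \cite{Mar}, Hu--Nelson \cite{HN} and Yang \cite{Y2}, which rest on upper bounds for amplified moments. At finite places, \cite{Mar,HN} use microlocalized vectors at levels that are squares. Yang \cite{Y2} also bounds a mixed moment over a spectral window from below, and Nelson--Venkatesh \cite{NV} evaluate an average over the smaller group. For $n\ge2$ we know of no earlier asymptotic formula for \eqref{def-moment} at the convexity barrier.
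\item We borrow several ideas. That the centre of $\GL(n)$ produces the saving is due to Nelson \cite{N1}. The balance between a lattice point count and a mirabolic $L^2$-bound in \S\ref{sec:off} comes from \cite{N2}. Howe vectors are classical \cite{Ba1}, and row-wise congruence subgroups occur in \cite{AKY}. Case (b) of Lemma \ref{lem-dim} adapts an argument of Lapid \cite{Lap}, and the multiplier in \S\ref{sec:spectral} is in the spirit of Lindenstrauss--Venkatesh \cite{LV}.
\end{enumerate}

\subsection{High-level sketch}

We integrate the automorphic kernel on $\GL(n+1)$ against $\phi(x)\overline{\phi(y)}$, where $\phi\in\pi$. The rational points are indexed by a column $b$ and a row $c$. Those with $b=0$ or $c=0$ give the main term. The others contribute matrix coefficients $\langle V_x,\rho(g)V_y\rangle$, where $V_x\in\rho$ records the values of $\phi$ on the orbit of $x$ under a compact group.

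We know two things about $V_x$. It is an eigenvector of the centre of $\GL_n(\fo)$. Also, by Bessel's inequality, its mass is spread over the characters of the unipotent group in the last column. Two applications of Cauchy--Schwarz, inside a subgroup of rank one, turn these facts into a saving of $N(\q)^{-1/4}$ (Proposition \ref{prop-key}). No stationary phase is used, so the level need not be deep.

High in the cusp there are many pairs $(b,c)$. Their number is bounded by two mirabolic Eisenstein series at $s=1+\epsilon$, which we integrate against $|\phi|^2$ by the Rankin--Selberg method.

\section{Basic notations}

We write $G_m=\GL(m)$, $G=G_{n+1}$ and $H=G_n$, and embed $G_{m-1}$ in the upper left corner of $G_m$. The centre of $G$ is $Z$. We let $e_m=(0,\dots,0,1)$, with stabilizer $P_m$, and let $B_m^-$ be the lower Borel subgroup. The matrices
\[
n^+(b):=\mat{1_n&b\\&1},\qquad n^-(c):=\mat{1_n&\\c&1}
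\]
form the groups $U^+$ and $U^-$. We put $g^\iota:=g^{-\top}$ and $f^*(g):=\overline{f(g^{-1})}$. We write $[H]=H(F)\backslash H(\A)$, and $[H]_t$ for the part with $|\det x|=t$, so that $\int_{[H]}=\int_0^\infty\int_{[H]_t}\dd^\times t$.

To $g\in G$ we attach the idempotent of rank one
\[
E(g):=g\,e_{n+1}^\top e_{n+1}\,g^{-1}=\mat{*&\beta(g)\\ \alpha(g)&1+u(g)}.
\]
It determines the coset $gZH$. The function $u$ is bi-invariant under $ZH$, and $u(g^{-1})=u(g)$. If $u(g)\ne-1$, then $g=zn^+(b)n^-(c)h$ uniquely, with $z\in Z$ and $h\in H$, and
\begin{equation}\label{E-coords}
u=cb,\quad\beta=(1+u)b,\quad\alpha=-c,\quad \alpha\beta=-u(1+u),\quad E=\mat{\beta\alpha/(1+u)&\beta\\ \alpha&1+u}.
\end{equation}

At a finite place, $\fo,\p,\varpi$ have their usual meaning and $p:=N(\p)$. Haar measures give volume one to the groups of integral points. We conjugate the global generic character by a fixed diagonal matrix so that it is unramified at every finite place. Up to constants, this only multiplies global zeta integrals at $1/2+s$ by $\Delta^{sn(n+1)/2}$.

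The value of $\epsilon>0$ may change from line to line. We use $\prod_{v\mid\q}(k_v+1)^{O(1)}\ll N(\q)^\epsilon$ without comment.

\section{Preliminaries and set-up}

\subsection{Whittaker models}

A Whittaker function in a generic unitary representation of $G_m(F_v)$ is determined by its restriction to $P_m$, and the norm $\|W\|^2:=\int_{N_{m-1}\backslash G_{m-1}}|W|^2$ is $G_m$-invariant \cite{Ber,Ba2}. It is preserved by $W\mapsto\tilde W$, where $\tilde W(g)=W(w_mg^\iota)$ and $w_m$ is the long Weyl element. Integrating first over $N_n\backslash P_n$, one gets for $W,W'\in\pi_v$ and a Schwartz function $\Phi$ on $F_v^n$
\begin{equation}\label{RS-one}
\int_{N_n\backslash H}W(x)\overline{W'(x)}\Phi(e_nx)|\det x|\dd x=\zeta_v(n)\langle W,W'\rangle\int_{F_v^n}\Phi .
\end{equation}
At an archimedean place $\zeta_v(n)$ is to be read as a positive constant. Every $\pi_v$ is $\vartheta$-tempered for some $\vartheta=\vartheta(n)<1/2$ \cite{LRS,MS}. We realize $\pi$ in its $\overline\psi$-Whittaker model.

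\subsection{Zeta integrals and conductors}

The local integral
\[
\Psi_v(1/2+s,W,W'):=\int_{N_n\backslash H}W(x)W'(x)|\det x|^s\dd x\qquad(W\in\Pi_v,\ W'\in\pi_v)
\]
converges for $\Re s>\vartheta-1/2$ if $\Pi_v$ is tempered. By \cite{JPSS2,Jac} it continues meromorphically and
\begin{equation}\label{LFE}
\Psi_v(1/2-s,\tilde W,\tilde W')=\omega_{\pi_v}(-1)^n\gamma_v(1/2+s,\Pi_v\otimes\pi_v)\Psi_v(1/2+s,W,W').
\end{equation}
A generic representation of $G_m$ with a $K(\p^k)$-fixed vector has conductor exponent at most $mk$, by the Godement--Jacquet functional equation. The exponent of a pair is bounded linearly by those of its members \cite{BH}. So the conductors of $\pi$ and $\pi\otimes\tilde\pi$ are $\ll N(\q)^{O(1)}$. Li's bound at the edge of the critical strip (\cite{Li}; see \cite[\S3]{HT} for number fields) then gives, for fixed $\sigma>1$,
\begin{equation}\label{Li}
L^T(\sigma,\pi\otimes\tilde\pi),\ R,\ R_0\ll N(\q)^\epsilon .
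\end{equation}

\subsection{The Plancherel formula}\label{sec:plancherel}

Let $f'\in C_c^\infty(G(F_v),\omega_v^{-1})$, and write $\B(\Pi)$ for an orthonormal basis. For a constant multiple $\mu_v$ of the Plancherel measure one has
\begin{equation}\label{plancherel}
\int_{N_{n+1}}f'(x^{-1}n'y)\psi(n')\dd n'=\int\sum_{W\in\B(\Pi)}\Pi(f')W(x)\overline{W(y)}\dd\mu_v(\Pi).
\end{equation}
The right side converges absolutely in the space of Whittaker functions of tempered growth in $x$ and $y$; see \cite[\S2.14]{BP}. At a finite place the constant is $\zeta_v(1)\cdots\zeta_v(n)$, as Macdonald's formula shows on taking for $f'$ the unit of the spherical Hecke algebra.

\subsection{Periods}\label{sec:periods}

Let $\Phi$ be an automorphic form on $G$, with constant terms $\Phi_{U^\pm}$, and let $\phi\in\pi$. For large $\Re s$,
\begin{equation}\label{unfold}
\int_{[H]}(\Phi-\Phi_{U^+})(x)\phi(x)|\det x|^s\dd x=\Psi(1/2+s,\Phi,\phi),
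\end{equation}
where $\Psi$ is the global Whittaker integral, which vanishes unless $\Phi$ is generic; see \cite[\S4.7]{JN} and \cite[Proposition 4.1]{JN2}. If $\Phi\in\Pi$ is factorizable, with Whittaker function $\prod_vW_{\Phi,v}$ spherical and normalized outside $T$, we define $\ell^T(\Pi)$ by $\|\Phi\|^2=\ell^T(\Pi)\prod_{v\in T}\|W_{\Phi,v}\|^2$. We absorb constants depending on $F$ and $n$ into $\ell^T$. For cuspidal $\Pi$,
\begin{equation}\label{harmonic}
\ell^T(\Pi)=c'(F,n)\,\zeta^T(n+1)^{-1}\operatorname*{Res}_{s=1}L^T(s,\Pi\otimes\tilde\Pi).
\end{equation}

\section{Choices of test functions and test vectors}\label{sec:choices}

We choose $f=\otimes f_v\in C_c^\infty(G(\A),\omega^{-1})$, and $\phi\in\pi$ with Whittaker function $\otimes W_v$.

\subsection{Unramified places}
For $v\notin T$, $f_v$ is the unit of the spherical Hecke algebra, and $W_v$ is spherical with $W_v(1)=1$.

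\subsection{Level places}\label{sec:level}
Let $v\mid\q$. For Howe type, let $w\in\rho$ be a unit Howe vector, and let $W_v\in\pi_v$ be the Howe vector for $\overline\psi$ with $\vol(N_n\backslash N_nJ_n)|W_v(1)|^2=1$. It exists by Lemmas \ref{lem-support} and \ref{lem-dim}. For Hecke type, let $w$ be a unit vector and let $W_v$ be spherical with $W_v(1)=1$. In both cases we put
\[
f_v(g):=\frac{\dim\rho}{\vol(Z\backslash\fK)}\langle w,\rho(g)w\rangle\mathbf 1_{\fK}(g).
\]
Then $f_v=f_v*f_v^*$, and $\Pi(f_v)$ projects onto the span of the copies of $w$ in $\Pi$.

We treat the two types together. For Howe type, let $L_+$ and $L_-$ be the upper right and lower left blocks of $\fA_{n+1}$, and let $L_+^0$ be the upper right block of $\fJ_{n+1}$. For Hecke type, put $\Kc_n=J_n=H(\fo)$, $L_+=L_+^0=\fo^n$ and $L_-=\p^k\fo^n$. In both cases
\begin{equation}\label{axioms}
\begin{gathered}
\fK\cap H=\Kc_n,\qquad L_-L_+\subset\fo,\qquad L_-L_+^0\subset\p^k,\\
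\beta(g)\in L_+,\quad\alpha(g)\in L_-,\quad u(g)\in\fo\qquad(g\in\fK).
\end{gathered}
\end{equation}
For Howe type, the third relation holds because $\fJ_{n+1}$ is an ideal, and the last three because $E(g)\in\fA_{n+1}$. When $\fK$ is the normalizer, the first holds because an element that shifts a lattice chain non-trivially fixes no non-zero vector. We put
\[
\sA_v:=L_+/L_+^0,\qquad\nu_v:=[\Kc_n:J_n],\qquad\Vc_v:=\operatorname{span}\,\pi_v(\Kc_n)W_v .
\]
The module $\sA_v$ is killed by $\p^k$.

\subsection{Fixed places}
For $v\in S$ we take any smooth $W_v\ne0$ and any $f_v$, subject to one standing assumption:
\begin{equation}\label{support}
\text{for some $v\in T$, $u(g)\notin\{-1,-1/2\}$ on the support of $f_v*f_v^*$.}
\end{equation}
This is automatic if there is a place of Hecke type. It also holds if one $f_v$ with $v\in S$ is supported close to $Z(F_v)$, as in \cite{JN}.

\subsection{The weight}
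For $v\in T$ we define
\[
\Hc_v(\Pi_v):=\sum_{W\in\B(\Pi_v)}|\Psi_v(1/2,\Pi_v(f_v)W,W_v)|^2 .
\]
Then \eqref{def-moment} equals
\[
\M(f):=\int_{\gen}\sum_{\Phi\in\B(\Pi)}|\Psi(1/2,\Pi(f)\Phi,\phi)|^2\dd\Pi .
\]
This also gives the meaning of \eqref{def-moment} if a non-tempered local integral has a pole at $1/2$, which is then cancelled in the global product.

\part{Relative trace formula}

\section{The spectral side}\label{sec:spectral}

Let $K_f(x,y):=\sum_{\gamma\in Z(F)\backslash G(F)}f(x^{-1}\gamma y)$. For $t>0$ put
\[
P^f_t(g):=\int_{[H]_t}K_f(x,g)\phi(x)\dd x .
\]
Define $P^{f,\pm}_t$ in the same way, using the constant term of $K_f(\cdot,g)$ along $U^\pm$. As $\phi$ is cuspidal, these functions decay rapidly on $Z(\A)\backslash[G]$. If $\Phi$ has central character $\omega$, then $\int P_t^f\Phi=\int_{[H]_t}(R(f)\Phi)\,\phi$, and likewise for $P_t^{f,\pm}$. All norms in this section are $L^2$-norms.

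\begin{lem}\label{lem-P}
The norm $\|P_t^f-P_t^{f,+}\|$ decays rapidly as $t\to\infty$, and $\|P_t^f-P_t^{f,-}\|$ decays rapidly as $t\to0$. If $\Pi$ occurs in the spectral decomposition and $\Phi\in\Pi$, then $\int P_t^{f,\pm}\Phi$ vanishes unless $\Pi=\Pi_w$ with $w\in i\Rr$. In that case it is a multiple of $t^{w\pm1/2}$.
\end{lem}

\begin{proof}
As $\Phi$ runs over the unit vectors of $L^2$, the functions $R(f)\Phi$ have uniform moderate growth, with constants independent of $\Phi$. Write $x\in[H]_t$ as a positive scalar times $x^1\in[H]_1$. Fourier expansion along $U^+$ and partial integration give
\[
\bigl(R(f)\Phi-(R(f)\Phi)_{U^+}\bigr)(x)\ll_{f,A}t^{-A}\|x^1\|^{O_A(1)}\qquad(t\ge1).
\]
Integrating against $\phi$ proves the first claim, and $g\mapsto g^\iota$ gives the second.

A constant term along $U^\pm$ pairs non-trivially with $\phi$ only if the cuspidal support of $\Phi$ lies on $G_n\times G_1$ and contains some $\tilde\pi|\det|^w$. Since $n\ge2$, no residual representation has such a support \cite{MW}. Hence $\Pi=\Pi_w$, and the exponents are those of the induced representation.
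\end{proof}

If \eqref{cond-E} holds then $P_t^{f,\pm}=0$. In general we remove these terms with a Hecke operator. Let $\fl\notin T$ be a prime whose norm $L$ is large in terms of $n$. Let $\sT$ be the spherical Hecke operator at $\fl$ whose eigenvalue $\lambda_\Pi$ is the sum of the Satake parameters. Then $|\lambda_\Pi|\le(n+1)L^{1/2}$ for generic unitary $\Pi$, and
\[
\lambda_{\Pi_w}=Q(L^w),\qquad Q(X):=\overline{\lambda_\pi}X^{-1}+\omega\omega_\pi(\varpi_\fl)X^n .
\]
Put $Q_0:=Q(L^{1/2})$, so that $|Q_0|\ge L^{n/2}-n$. The operator
\[
z:=|Q_0|^{-2}(\sT-Q_0)(\sT^*-\overline{Q_0})
\]
acts on a generic unitary $\Pi$ by
\begin{equation}\label{z-size}
z(\Pi)=|1-\lambda_\Pi/Q_0|^2=1+O(L^{-1/2}).
\end{equation}
Under \eqref{cond-E} we do not use $\fl$, and set $z:=1$ and $L:=1$.

\begin{prop}\label{prop-spec}
There are finitely many integers $m_i$ and test functions $f_i$, differing from $f$ only at $\fl$ and with $\sum f_i=z*f$, such that $\tilde P_t:=\sum_iP^{f_i}_{L^{m_i}t}$ decays rapidly in norm as $t\to0$ and as $t\to\infty$, and
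\[
\M(z*f)=\Bigl\|\int_0^\infty\tilde P_t\dd^\times t\Bigr\|^2 .
\]
\end{prop}

\begin{proof}
Let $\sS$ be the shift $t\mapsto Lt$, and let $\sT$ act through the test function. Put $\tilde P:=\mathsf ZP^f$, where $\mathsf Z:=1$ under \eqref{cond-E} and otherwise
\[
\mathsf Z:=|Q_0|^{-2}\bigl(\sT-Q(L^{1/2}\sS)\bigr)\bigl(\sT^*-\overline Q(L^{1/2}\sS^{-1})\bigr).
\]
Here $\overline Q$ has the conjugate coefficients. By Lemma \ref{lem-P} and Parseval, the first factor kills $P^{f,-}$ and the second kills $P^{f,+}$. So $\tilde P=\mathsf Z(P^f-P^{f,\pm})$ for either sign, which gives the decay.

For $\Phi\in\Pi$, the Mellin transform of $t\mapsto\int\tilde P_t\Phi$ is entire for the same reason. By \eqref{unfold}, for large $\Re s$ it equals $\Psi(1/2+s,\Pi(f)\Phi,\phi)$ times the value of $\mathsf Z$ at $\sT=\lambda_\Pi$, $\sS=L^{-s}$. We put $s=0$ and apply Parseval.
\end{proof}

\section{The geometric side}

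Let $f'$ be one of the functions $f_i*f_j^*$, or their sum $(z*f)*(z*f)^*$. Put
\[
\Gc(t)=\Gc_{f'}(t):=\int_{[H]_t}\int_{[H]}K_{f'}(x,y)\phi(x)\overline{\phi(y)}\dd y\dd x .
\]
This converges absolutely, since the inner integral of $|K_{f'}|$ grows polynomially in $x$.

\subsection{The orbits}

By \eqref{support}, only $\gamma$ with $u(\gamma)\notin\{-1,-1/2\}$ contribute. We write $\gamma=n^+(b)n^-(c)h$ and unfold the sum over $h$:
\[
\Gc(t)=\int_{[H]_t}\sum_{b,c}\int_{H(\A)}f'\bigl(n^+(x^{-1}b)n^-(cx)y\bigr)\phi(x)\overline{\phi(xy)}\dd y\dd x .
\]
Let $\Gc^+,\Gc^-,\Gc^0,\Gc^*$ be the parts with $c=0$, with $b=0$, with both zero, and with neither zero. Then $\Gc=\Gc^++\Gc^--\Gc^0+\Gc^*$, and $\Gc^0$ is constant. We show in \S\ref{sec:off} that $\Gc^*$ is integrable.

Since $\phi$ decays rapidly, so does $\Gc^+(t)-\Gc^0$ as $t\to0$. Poisson summation in $b$ shows that $\Gc^+(t)-c_+t$ decays rapidly as $t\to\infty$, where $c_+t$ is the zero frequency. The substitution $g\mapsto g^\iota$ exchanges $\Gc^+(t)$ and $\Gc^-(1/t)$. Hence the integrals
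\[
I^\pm(s):=\int_0^\infty\bigl(\Gc^\pm(t)-c_\pm t^{\pm1}\bigr)t^s\dd^\times t\qquad(\pm\Re s>0)
\]
continue to $|\Re s|<1$, with polar parts $\pm\Gc^0/s$. Splitting the constant $\Gc^0$ at $t=1$, we get
\begin{equation}\label{reg}
\int^{\mathrm{reg}}\Gc:=\int_0^\infty\bigl(\Gc(t)-c_+t-c_-t^{-1}\bigr)\dd^\times t=(I^++I^-)(0)+\int_0^\infty\Gc^*(t)\dd^\times t .
\end{equation}
The functional $\int^{\mathrm{reg}}$ on $L^1\oplus\C t\oplus\C t^{-1}$ is linear and invariant under dilations, and it extends the usual integral.

\subsection{The main term}

Write $\MT(f)$ for the main term of \eqref{main-formula}. To define $\MT(z*f)$ we add $\fl$ to $T$.

\begin{lem}\label{lem-MT}
For $f'=f*f^*$ we have $(I^++I^-)(0)=\MT(f)$, and similarly for $z*f$. In particular $\MT(f)$ does not change when $T$ is enlarged.
\end{lem}

\begin{proof}
The non-zero frequencies form the orbit $P_n(F)\backslash H(F)$. We unfold this sum and then the Fourier expansion of $\phi$, as in \cite[\S10.1]{JN}. For large $\Re s$ this gives
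\[
I^+(s)=c\,\Delta^{sn(n+1)/2}L^T(1+s,\pi\otimes\tilde\pi)\prod_{v\in T}I_v^+(s),
\]
where
\begin{equation}\label{Iv}
I_v^+(s):=\int_{N_n\backslash H}\int_HW_v(x)\overline{W_v(xy)}\int_{F_v^n}f'_v(n^+(b)y)\psi(e_nxb)\dd b\dd y\,|\det x|^{1+s}\dd x .
\end{equation}
Substitute $b\mapsto x^{-1}b$ and $y\mapsto x^{-1}y$, and fold the $y$-integral over $N_n$. Then $I_v^+(s)$ becomes the integral of the left side of \eqref{plancherel} against $W_v(x)\overline{W_v(y)}|\det x|^s$. So for $\Re s>\vartheta-1/2$ we have $I_v^+(s)=\int h_v(\Pi;s)\dd\mu_v(\Pi)$, where
\[
h_v(\Pi;s):=\sum_{W\in\B(\Pi)}\Psi_v(1/2+s,\Pi(f'_v)W,W_v)\overline{\Psi_v(1/2,W,W_v)}.
\]
The convergence is absolute and locally uniform in $s$, and $h_v(\Pi;0)=\Hc_v(\Pi)$.

We apply the same computation to $f'(g^\iota)$ and $\phi(x^\iota)$ at $-s$. Using \eqref{LFE} and $|\gamma_v(1/2)|=1$, we obtain near $s=0$
\begin{gather*}
I^-(s)=c\,\Delta^{-sn(n+1)/2}L^T(1-s,\pi\otimes\tilde\pi)\prod_{v\in T}I_v^-(s),\\
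I_v^-(s):=\int h_v(\Pi;s)\frac{\gamma_v(1/2+s,\Pi\otimes\pi_v)}{\gamma_v(1/2,\Pi\otimes\pi_v)}\dd\mu_v(\Pi).
\end{gather*}
When we add the two Laurent expansions, the poles and the derivatives of the $h_v$ cancel. What remains is $\MT(f)$.
\end{proof}

\begin{prop}\label{prop-RTF}
With $f'=(z*f)*(z*f)^*$ we have
\[
\M(z*f)=\MT(z*f)+\int_0^\infty\Gc^*_{f'}(t)\dd^\times t .
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop-spec}, $\M(z*f)$ is the integral of the rapidly decaying function
\[
t\mapsto\int_0^\infty\langle\tilde P_t,\tilde P_{t'}\rangle\dd^\times t'=\sum_{i,j}\Gc_{f_i*f_j^*}(L^{m_i}t).
\]
This integral equals $\sum_{i,j}\int^{\mathrm{reg}}\Gc_{f_i*f_j^*}=\int^{\mathrm{reg}}\Gc_{f'}$. Now use \eqref{reg} and Lemma \ref{lem-MT}.
\end{proof}

\section{The remaining orbits}\label{sec:off}

This section uses three local results from Part \ref{part-local}, namely Lemma \ref{lem-mass}, Lemma \ref{lem-dim} and Proposition \ref{prop-key}. We write $\Kc,J,\sA,\nu,\Vc$ for the products over $v\mid\q$ of $\Kc_n,J_n,\sA_v,\nu_v,\Vc_v$, the last being a tensor product.

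\begin{prop}\label{prop-off}
There is $B=B(n)\ge1$ such that
\[
\int_0^\infty|\Gc^*_{f'}(t)|\dd^\times t\ll L^B\m N(\q)^{-1/4+\epsilon}.
\]
If $L=1$ and every $v\mid\q$ is of Hecke type, the left side is $\ll_A\m N(\q)^{-A}$ for every $A$.
\end{prop}

For $x\in H(\A)$ put
\[
\hgt_1(x):=\sup_{0\ne\xi\in F^n}\frac{|\det x|}{\|\xi x\|^n},\qquad\hgt(x):=\max\bigl(\hgt_1(x),\hgt_1(x^\iota)\bigr),
\]
where $\|\cdot\|$ is the adelic norm. The function $\hgt$ is invariant under $H(F)$ and the centre, and $\hgt\gg1$.

\subsection{Counting}

Fix a compact set $\Omega=\Omega_S\times\prod_{v\notin S}\fo_v^n$ in $\A^n$. For $\fa\mid\q$, let $\mathcal N(x,\fa)$ count the pairs of a non-zero rational column $\beta$ and a non-zero rational row $\alpha$ with
\[
x^{-1}\beta\in\fa\fl^{-4}\Omega,\qquad\alpha x\in\fl^{-4}\Omega .
\]

\begin{lem}\label{lem-count}
We have $\int_{F^\times\backslash\A^\times}\mathcal N(yx,\fa)\dd^\times y\ll L^{O(1)}N(\fa)^{-1}\hgt(x)^{1+\epsilon}$. The integral vanishes unless $\hgt(x)\gg L^{-8}N(\fa)$.
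\end{lem}

\begin{proof}
By reduction theory we may assume that $x$ is $\diag(a_1,\dots,a_n)$ times an element of a fixed compact set, where $t_i:=|a_i|$ satisfy $t_1\ge\dots\ge t_n$. Then
\[
\hgt(x)\gg\max\Bigl(\prod_it_i/t_n,\ \prod_it_1/t_i\Bigr)\ge t_1/t_n .
\]
The dilate of a fixed compact subset of $\A$ by an idele $a$ contains $O(|a|)$ non-zero elements of $F$. So the number of $\beta$ is at most $\prod_i(1+O(L^4t_i/N(\fa)))-1$, and similarly for $\alpha$. Hence
\[
\mathcal N(x,\fa)\ll L^{O(1)}N(\fa)^{-1}\prod_i\max(t_i,1/t_i),
\]
and $\mathcal N(x,\fa)=0$ unless $t_1\gg L^{-4}N(\fa)$ and $t_n\ll L^4$. In that case some $\tau\in[t_n,t_1]$ satisfies $L^{-4}\ll\tau\ll L^4$. The function $\sum_i|\log t_i-\log\tau|$ is convex in $\log\tau$, so on $[t_n,t_1]$ it is largest at an endpoint. It follows that $\prod_i\max(t_i,1/t_i)\ll L^{O(1)}\hgt(x)$.

Replacing $x$ by $yx$ multiplies each $t_i$ by $|y|$. The two conditions above confine $\log|y|$ to an interval of length $\log(L^8t_1/(t_nN(\fa)))+O(1)$. Both claims follow.
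\end{proof}

\subsection{Mass in the cusp}

For $v\mid\q$ choose a diagonal matrix $a_v$ with $L_-=\fo^na_v^{-1}$, and put $a:=(a_v)_{v\mid\q}$. For $W'\in\Vc$, let $\phi_{W'}\in\pi$ be obtained from $\phi$ by replacing $W_\q$ with $W'$.

\begin{lem}\label{lem-cusp}
For a unit vector $W'\in\Vc$ and fixed $\sigma>1$,
\[
\int_{\A^\times\backslash[H]}|\phi_{W'}(x)|^2\hgt(xa)^\sigma\dd x\ll N(\q)^{O(\sigma-1)+\epsilon}.
\]
If every $v\mid\q$ is of Hecke type, the left side is $\ll N(\q)^\epsilon$.
\end{lem}

\begin{proof}
Substitute $x\mapsto xa^{-1}$. This replaces $W'$ by a unit vector $W''$, which is spherical at the places of Hecke type and fixed by $K(\p^{O(k)})$ at the others. We bound $\hgt_1(x)^\sigma$ by the Eisenstein series $\sum_{\xi\in\mathbb P^{n-1}(F)}|\det x|^\sigma\|\xi x\|^{-n\sigma}$ and unfold. The result is $L^T(\sigma,\pi\otimes\tilde\pi)$, times a fixed convergent integral at $S$, times
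\[
\int_{N_n(F_\q)\backslash H(F_\q)}|W''(x)|^2\mathbf 1_{\fo_\q^n}(e_nx)|\det x|^\sigma\dd x .
\]
The invariance of $W''$ and its equivariance under $N_n$ show that, on the support of the integrand, $|\det x|_v\le p^{O(k)}$ at places of Howe type and $|\det x|_v\le1$ at places of Hecke type. At $\sigma=1$ the integral equals $\zeta_\q(n)\ll1$, by \eqref{RS-one}. Now use \eqref{Li}. The term $\hgt_1(x^\iota)$ is treated in the same way, with $\tilde\pi$ in place of $\pi$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-off}}

Let $\Gamma^*$ be the set of $\gamma\in Z(F)\backslash G(F)$ that have $u(\gamma)\notin\{-1,-1/2\}$ and are neither block upper nor block lower triangular. It is stable under inversion. Let $\mathcal S$ be the union of the support of $f'$ and its inverse.

Let $\lambda_x$ be the linear form $W'\mapsto\phi_{W'}(x)$ on $\Vc$, and let $\Theta=\otimes_{v\mid\q}\Theta_v$ be the map of \S\ref{sec:key}. Thus $\Theta\lambda_x$ is the average of $\phi(xh)\rho(h)w$ over $h\in\Kc$. In the definition of $\Gc^*(t)$ we replace $(x,y)$ by $(xh,yh')$ and average over $h,h'\in\Kc$. With $g=x^{-1}\gamma y$, this turns $f_\q(g)\phi(x)\overline{\phi(y)}$ into
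\[
f_\q(1)\,\mathbf 1_{\fK}(g_\q)\,\langle\Theta\lambda_x,\rho(g_\q)\Theta\lambda_y\rangle .
\]
Proposition \ref{prop-key} bounds the operator norm of $\Theta_v^*\rho(g_v)\Theta_v$, and these norms multiply. For $g\in\mathcal S$ the product formula gives $\prod_{v\mid\q}|1+2u(\gamma)|_v^{-1}\ll L^{O(1)}$. Let $\p_v^{l_v}$ be the annihilator of $\beta(g)=x^{-1}\beta(\gamma)$ in $\sA_v$. By Cauchy--Schwarz and the symmetry $(x,\gamma,y)\mapsto(y,\gamma^{-1},x)$,
\begin{equation}\label{CS}
\int_0^\infty|\Gc^*(t)|\dd^\times t\ll L^{O(1)}N(\q)^\epsilon f_\q(1)\,|\sA|\nu^{-2}\|W_\q\|^2\,(\Sigma_{1/2}\Sigma_0)^{1/2},
\end{equation}
where
\[
\Sigma_\eta:=\int_{[H]}\int_{[H]}\sum_{\gamma\in\Gamma^*}\mathbf 1_{\mathcal S}(x^{-1}\gamma y)\,\|\lambda_x\|^2\prod_{v\mid\q}N(\p_v)^{-\eta l_v}\dd y\dd x .
\]

We unfold the $y$-integral to $H(\A)$, so that $\gamma$ runs over $\Gamma^*/H(F)$. For given $x$ and $\gamma$, two admissible $y$ differ by an element of $\mathcal S^{-1}\mathcal S\cap H(\A)$. By \eqref{axioms} this set has volume $\ll L^{O(1)}\vol(\Kc)$. By \eqref{E-coords}, the non-zero vectors $\beta=\beta(\gamma)$ and $\alpha=\alpha(\gamma)$ determine $\gamma H(F)$ up to two choices.

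The matrix $E(g)=x^{-1}E(\gamma)x$ is bounded at $S$, has entries in $\fl^{-4}$ at $\fl$, and is integral at the other places outside $\q$. At $v\mid\q$, \eqref{axioms} shows that $(xa)^{-1}\beta$ and $\alpha xa$ are integral. Since $L_+^0\subset\p^ka_v\fo^n$, we even have $(xa)^{-1}\beta\in\p_v^{k_v-l_v}\fo^n$. So $(\beta,\alpha)$ is counted by $\mathcal N(xa,\fa)$, where $\fa=\prod\p_v^{k_v-l_v}$. Lemma \ref{lem-count} now gives
\[
\Sigma_\eta\ll L^{O(1)}\vol(\Kc)\sum_{\fa\mid\q}\frac{N(\fa)^{\eta-1}}{N(\q)^\eta}\int_{\A^\times\backslash[H]}\|\lambda_x\|^2\hgt(xa)^{1+\epsilon}\dd x .
\]
We have $\|\lambda_x\|^2=\sum_{W'\in\B(\Vc)}|\phi_{W'}(x)|^2$. By Lemmas \ref{lem-cusp} and \ref{lem-dim}, the last integral is $\ll N(\q)^\epsilon\nu/|\sA|$. Since $\vol(\Kc)=\nu\vol(J)$, the right side of \eqref{CS} is
\[
\ll L^{O(1)}N(\q)^{-1/4+\epsilon}f_\q(1)\vol(J)\|W_\q\|^2 .
\]
Lemma \ref{lem-mass} gives the first claim.

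If every place is of Hecke type, then all $l_v$ vanish and only $\fa=\q$ occurs. For $L=1$, Lemma \ref{lem-count} forces $\hgt(xa)\gg N(\q)$. We may then insert the factor $(\hgt(xa)/N(\q))^A$ and use the second part of Lemma \ref{lem-cusp}.\qed

\part{Local computations}\label{part-local}

Throughout this part $v\mid\q$, and we mostly drop it from the notation. Implied constants depend only on $n$.

\section{The spectral weights}

For Howe type we use the following duality. An integer is at least $\lfloor y\rfloor$ exactly when it exceeds $y-1$, and $x_m=x_{m-1}+r_{m-1}+1$. Hence
\begin{equation}\label{duality}
\text{the annihilator under $\psi$ of the upper right block of $\fA_m$ is the row lattice $e_{m-1}\fJ_{m-1}$.}
\end{equation}

\subsection{Support of Howe vectors}

\begin{lem}\label{lem-support}
Let $v$ be of Howe type, and let $X$ be $P_m$ or $P_m\cap\Kc_m$. Suppose that $\Xi:X\to\C$ satisfies $\Xi(n'gj)=\psi(n')\psi(j)\Xi(g)$ for $n'\in N_m\cap X$ and $j\in J_m\cap X$. Then $\Xi$ is supported on $(N_m\cap X)(J_m\cap X)$. Consequently:
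\begin{enumerate}
\item An irreducible generic representation has at most one Howe vector $W$ up to scalars. It satisfies $W(1)\ne0$, and $W|_{G_{m-1}}$ is supported on $N_{m-1}J_{m-1}$.
\item In a unitary representation of $\Kc_m$, the translates of a Howe vector by representatives of $(P_m\cap\Kc_m)J_m/J_m$ are orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $m$. It is enough to consider $h\in G_{m-1}\cap X$ with $\Xi(h)\ne0$. For $b$ in the upper right block of $\fA_m$, the identity $hn^+(b)=n^+(hb)h$ gives $\psi(e_{m-1}b)=\psi(e_{m-1}hb)$. By \eqref{duality}, $e_{m-1}h$ is the last row of an element of $1+\fJ_{m-1}$. So $h\in P_{m-1}(1+\fJ_{m-1})$, and we apply the induction hypothesis to $\Xi|_{P_{m-1}\cap X}$. For (1) take $\Xi=W$, and for (2) take the diagonal matrix coefficient.
\end{proof}

\subsection{The weight and its mass}

\begin{lem}\label{lem-mass}
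The weight $\Hc_v$ has the three properties listed in Theorem \ref{thm-main}, and
\[
\m_v:=\int\Hc_v\dd\mu_v=\zeta_v(n)f_v(1)\vol(J_n)\|W_v\|^2 .
\]
For Howe type, $\Fc(\rho)$ has Plancherel measure $f_v(1)$, and
\begin{equation}\label{size}
f_v(1)\gg\prod_{i=1}^np^{\lceil\sum_{j>i}(r_j+1)\rceil}\ge p^{nk+1}.
\end{equation}
\end{lem}

\begin{proof}
Clearly $\Pi(f_v)=0$ outside $\Fc(\rho)$. For Hecke type our test data are those of \cite{JN}. For Howe type and $\Pi\in\Fc(\rho)$, Lemma \ref{lem-support} shows that $\Pi(f_v)$ projects onto the line of the Howe vector $W$. With $V_0=\vol(N_n\backslash N_nJ_n)$ it also gives
\[
\Psi_v(s,W,W_v)=V_0W(1)W_v(1),\qquad\|W\|^2=V_0|W(1)|^2 .
\]
So $\Hc_v(\Pi)=V_0|W_v(1)|^2=1$. Since $\tr\Pi(f_v)=1$ on $\Fc(\rho)$, and tempered representations are generic, the Plancherel measure of $\Fc(\rho)$ is $f_v(1)$.

Next, \eqref{Iv}, \eqref{RS-one} and Fourier inversion give, at any place,
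\begin{equation}\label{mass-general}
\int\Hc_v\dd\mu_v=I_v^+(0)=\zeta_v(n)\int_H(f_v*f_v^*)(y)\langle W_v,\pi_v(y)W_v\rangle\dd y .
\end{equation}
By Lemma \ref{lem-support}(2) the integrand is supported on $J_n$, where it equals $f_v(1)\|W_v\|^2$. For Hecke type this is obvious.

For \eqref{size}, note that a proportion $\asymp1$ of the elements of an order are units. Hence $\vol(\Kc_{n+1})\asymp\vol(\Kc_n)\vol(L_+)\vol(L_-)$. Also $\vol(J_n)$ is comparable with the volume of the strictly upper part of $\fA_n$ times that of the lower part of $\fJ_n$. By \eqref{duality}, column $m$ of the former cancels row $m-1$ of the latter, and the last row leaves $\vol(J_n)\asymp\vol(L_+)^{-1}$. Finally $\dim\rho\ge\nu$ by Lemma \ref{lem-support}(2), and $[\fK:Z\Kc_{n+1}]\le n+1$. So $f_v(1)\gg\vol(L_-)^{-1}$, which is the stated product.
\end{proof}

\begin{rmk}
For $v\in S$, formula \eqref{mass-general} shows that $\int\Hc_v\dd\mu_v>0$ when $f_v$ is a bump function supported close enough to the identity, modulo the centre. So the positivity condition in Theorem \ref{thm-main} can always be met together with \eqref{support}.
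\end{rmk}

\subsection{Examples of families}

\begin{lem}\label{lem-exhaust}
If $\fK=Z\Kc_{n+1}$, the sets $\Fc(\rho)$ partition the generic representations with central character $\omega_v$ that have a Howe vector. If all $r_i$ equal $k-1$, then an irreducible generic representation $\tau$ of $G_m$ has a Howe vector if and only if it has a non-zero $K(\p^k)$-fixed vector.
\end{lem}

\begin{proof}
The isotypic projections preserve the line of Howe vectors, so exactly one of them is non-zero on it. This proves the first claim.

For the second, conjugate by a diagonal matrix so that $\Kc_m=G_m(\fo)$ and $1+\fJ_m=K(\p^k)$. The additive character then has conductor $\p^k$. Suppose that $W\ne0$ is fixed by $K(\p^k)$. By the Iwasawa decomposition and normality, we may assume that $W(t)\ne0$ for a diagonal $t$. This forces $t_i/t_{i+1}\in\fo$, so $t^{-1}(B_m^-\cap K(\p^k))t\subset K(\p^k)$. By the Iwahori factorization, the average of $\tau(t)W$ over $K(\p^k)$ takes the value $W(t)$ at the identity. Averaging it against $\overline\psi$ over $N_m(\fo)$ gives a Howe vector. The converse is clear.
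\end{proof}

\begin{lem}\label{lem-carayol}
Let $\sigma$ be a Carayol representation of depth $r$. There is a datum of Howe type with all $r_i=r$ for which $\Fc(\rho)=\{\sigma\}$ and $f_v(1)=d(\sigma)$.
\end{lem}

\begin{proof}
By \cite{Car} (see also \cite[\S6]{BK}), $\sigma$ is compactly induced from an irreducible representation $\rho$ of the normalizer $\fK$ of a principal order $\fA$. If $r=0$, then $\rho$ is inflated from a cuspidal representation of $G(\fo/\p)$. If $r>0$, then $\rho$ contains the given stratum. By Frobenius reciprocity it remains to show that, in a suitable basis, $\fA=\fA_{n+1}$ and $\rho$ has a Howe vector. For $r=0$ this is the genericity of cuspidal representations of finite general linear groups.

Let $r>0$, let $\fP$ be the radical of $\fA$, and scale $\theta$ so that the stratum is the character $1+X\mapsto\psi(\tr\theta X)$ of $1+\fP^j$. Then $v(\theta)=-r-1$. As $\theta$ is minimal, the basis $1,\theta,\dots,\theta^n$ of $F_v[\theta]$ splits the chain of fractional ideals. In this basis $\fA=\fA_{n+1}$ and $\fP^{j+1}=\fJ_{n+1}$, and $\theta$ is a companion matrix. So $\rho$ has a non-zero vector on which $N':=N_{n+1}\cap(1+\fP^j)$ acts by $\psi$.

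We now treat the columns of $N_{n+1}\cap\Kc_{n+1}$ from right to left. Suppose that $N'$ and the columns beyond the $m$-th act by $\psi$ on some non-zero vector. The $m$-th column is abelian and preserves the space of such vectors. Take an eigenvector $w'$, with character $b\mapsto\psi(\xi b)$. This character agrees with $\psi$ on $N'$, so the row $\xi-e_{m-1}$ has positive depth. Hence $\xi=e_{m-1}h$ with $h\in G_{m-1}\cap(1+\fP)$. The element $h$ commutes with $N'$ modulo $1+\fP^{j+1}$ and fixes $\psi$ on the later columns. So $N'$ and all columns from the $m$-th on act on $\rho(h)w'$ by $\psi$. At $m=2$ we reach a Howe vector.
\end{proof}

\section{The dimension bound}

\begin{lem}\label{lem-dim}
A compatible $\pi_v$ has a Howe vector if $v$ is of Howe type. For both types, $\dim\Vc\ll(k+1)^n\nu/|\sA|$.
\end{lem}

\begin{proof}
For Hecke type all three quantities equal one. For Howe type, let $M$ be the cardinality of the strictly upper triangular part of $\fA_n/\fJ_n$. The index $\nu$ is comparable with the cardinality of the lower triangular part. For $j\le i$, the $(i,j)$ and $(j,i+1)$ entries of $\fA_{n+1}/\fJ_{n+1}$ have the same cardinality, because $v\mapsto-1-v$ matches the valuations that occur. Thus rows $1,\dots,n-1$ contribute $M$, and row $n$ contributes $|\sA|$. So $\nu/|\sA|\asymp M$.

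In case (a), realize $\pi_v$ by induction from $B_n^-$. We have $J_n=(B_n^-\cap(1+\fJ_n))(N_n\cap\Kc_n)$, and the inducing character is trivial on the first factor. So there is a Howe vector supported on $B_n^-J_n$. Its translates by $\Kc_n$ are supported on $B_n^-\Kc_n$ and fixed by $1+\fJ_n$. Hence
\[
\dim\Vc\le[\Kc_n:(B_n^-\cap\Kc_n)(1+\fJ_n)]\asymp M .
\]

In case (b) the Howe vector exists by Lemma \ref{lem-exhaust}, and $M=p^{kn(n-1)/2}$. We conjugate as in the proof of that lemma and bound the dimension of the whole space of $K(\p^k)$-fixed vectors $W$. Both $W|_{G_{n-1}}$ and $\tilde W|_{G_{n-1}}$ are supported on the sets $N_{n-1}\,t\,G_{n-1}(\fo)$ with $t$ diagonal and $v(t_1)\ge\dots\ge v(t_{n-1})\ge0$. Each such set carries a space of at most $M$ dimensions, and $O((k+1)^n)$ of them have $v(\det t)\le kn(n-1)$. It suffices to show that $W=0$ if $W$ vanishes on these.

Let $\tau$ be irreducible generic on $G_{n-1}$, let $W'\in\tau$, and put $X=p^{-s}$. Then
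\[
\frac{\Psi(s,W,W')}{L(s,\pi_v\otimes\tau)}\in X^{kn(n-1)+1}\C[X],\qquad\frac{\Psi(1-s,\tilde W,\tilde W')}{L(1-s,\tilde\pi_v\otimes\tilde\tau)}\in\C[X^{-1}].
\]
Up to sign, the second quotient is the first times the $\epsilon$-factor. For an additive character of conductor $\p^k$, this factor is a monomial in $X$ of degree at least $-kn(n-1)$. So both quotients vanish, for all $\tau$ and $W'$. By \cite[Lemme 3.2]{JPSS1}, applied to each value of $|\det|$, we get $W|_{G_{n-1}}=0$. Hence $W=0$.
\end{proof}

\section{The matrix coefficient bound}\label{sec:key}

For a linear form $\lambda$ on $\Vc$ define
\[
\Theta\lambda:=\nu^{-1}\sum_{h\in\Kc_n/J_n}\lambda(\pi_v(h)W_v)\,\rho(h)w .
\]

\begin{lem}\label{lem-spread}
The vector $V=\Theta\lambda$ is an eigenvector of $\diag(y1_n,\zeta)$ for all $y,\zeta\in\fo^\times$. Its components $V_\xi$ under $n^+(L_+)$ are indexed by the characters $\xi$ of $\sA$, and
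\[
\|V_\xi\|\le\nu^{-1}\|W_v\|\,\|\lambda\| .
\]
\end{lem}

\begin{proof}
The first claim holds because $\pi_v$ and $\rho$ have central characters. The rest is trivial for Hecke type. For Howe type, $n^+(b)$ acts on $\rho(h)w$ by $\psi(e_nh^{-1}b)$, which is trivial on $L_+^0$. By \eqref{duality}, the $h$ giving one character form a coset of $(P_n\cap\Kc_n)J_n$. By Lemma \ref{lem-support}(2), the vectors $\rho(h)w$ are orthonormal, and the vectors $\pi_v(h)W_v$ from one coset are orthogonal. Bessel's inequality gives
\[
\|V_\xi\|^2=\nu^{-2}\sum_h|\lambda(\pi_v(h)W_v)|^2\le\nu^{-2}\|W_v\|^2\|\lambda\|^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop-key}
Let $g\in\fK$ with $u:=u(g)\notin\{-1,-1/2\}$, and let $\p^l$ be the annihilator of $\beta:=\beta(g)$ in $\sA$. Then
\[
|\langle\Theta\lambda,\rho(g)\Theta\lambda'\rangle|\ll(l+1)p^{-l/4}|1+2u|^{-1/2}\,|\sA|\nu^{-2}\|W_v\|^2\,\|\lambda\|\,\|\lambda'\| .
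\]
\end{prop}

\begin{proof}
Put $V=\Theta\lambda$ and $V'=\Theta\lambda'$. We scale $\lambda$ and $\lambda'$ to have norm $\nu|\sA|^{-1/2}\|W_v\|^{-1}$. By Lemma \ref{lem-spread}, $\|V_\xi\|^2\le|\sA|^{-1}$ and $\|V\|,\|V'\|\le1$. We must show that
\begin{equation}\label{goal}
|\langle V,\rho(g)V'\rangle|^2\ll(l+1)^2p^{-l/2}|1+2u|^{-1}.
\end{equation}
This is trivial if $l=0$. So assume that $l\ge1$; then $v$ is of Howe type.

\emph{Step 1: the centre.} For $\zeta\in\fo^\times$ put
\[
g_\zeta:=g\diag(1_n,\zeta)g^{-1}=1+(\zeta-1)E(g),\qquad\varphi(\zeta):=|\langle\rho(g_\zeta)V,V\rangle| .
\]
The vector $\rho(g)V'$ is an eigenvector of the $g_\zeta$. Let $Y$ be an open subgroup of $\fo^\times$. Projecting $V$ to the corresponding eigenspace of $Y$, we see that the left side of \eqref{goal} is at most the mean of $\varphi$ over $Y$.

The corner entry of $g_\zeta$ is $d(\zeta):=1+(\zeta-1)(1+u)$. Let $D$ be the set of $\zeta\in\fo^\times$ for which it is a unit. Then $D\supset1+\p$, and
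\[
\varphi(\zeta)=\varphi(1/\zeta),\qquad d(\zeta)-\zeta d(1/\zeta)=(\zeta-1)(1+2u).
\]
If $1+2u$ is a unit, it follows that $\fo^\times=D\cup D^{-1}$, and we take $Y=\fo^\times$. Otherwise we take $Y=1+\p$, whose volume is $p^{-1}\ge|1+2u|$. In both cases it suffices to prove that $\int_D\varphi\ll(l+1)^2p^{-l/2}$. Let $D_j\subset D$ be given by $v(\zeta-1)=j$. The $D_j$ with $j\ge l$ have total volume at most $p^{-l}$. So it is enough to show that
\begin{equation}\label{goal-j}
\int_{D_j}\varphi(\zeta)\dd\zeta\ll(l+1)p^{-l/2}.
\end{equation}

\emph{Step 2: a factorization.} Let $\zeta\in D_j$, and write $\tau=\zeta-1$, $d=d(\zeta)$ and $\alpha=\alpha(g)$. By \eqref{E-coords},
\[
g_\zeta=d\cdot n^+(\tau\beta/d)\,h\,n^-(\tau\alpha/d),\qquad h=d^{-1}\Bigl(1_n+\frac{\tau\beta\alpha}{(1+u)d}\Bigr).
\]
All factors lie in $\Kc_{n+1}$, and $\alpha\beta=-u(1+u)$ gives $h\beta=\zeta d^{-2}\beta$. So $h_\zeta:=\zeta^{-1}d^2h\in\Kc_n$ fixes $\beta$, and therefore commutes with $n^+(\fo\beta)$. We move the scalar $\zeta d^{-2}\in H$ to the right, where it acts on $V$ by a number of modulus one. This gives
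\[
\varphi(\zeta)=\varepsilon(\zeta)\bigl\langle\rho\bigl(n^+(\tau\beta/d)\,h_\zeta\,n^-(\tau d\alpha/\zeta)\bigr)V,V\bigr\rangle,\qquad|\varepsilon(\zeta)|=1 .
\]
Conjugation by a unit scalar in $H$ leaves this inner product unchanged. We use the scalar $y\tau d/(\zeta\varpi^j)$, with any $y\in\fo^\times$. Putting $\kappa(\zeta):=\varpi^{-j}(\zeta-1)^2/\zeta\in\fo$, we obtain
\[
\int_{D_j}\varphi=\bigl\langle B_y\,\rho(n^-(\varpi^j\alpha/y))V,V\bigr\rangle,\qquad B_y:=\int_{D_j}\varepsilon(\zeta)\rho\bigl(n^+(y\kappa(\zeta)\beta)h_\zeta\bigr)\dd\zeta .
\]
Hence $\int_{D_j}\varphi\le\|B_y^*V\|$ for every $y\in\fo^\times$.

\emph{Step 3: Ramanujan sums.} For $t\in\fo$ let $Q_t$ be the mean of $\rho(n^+(yt\beta))$ over $y\in\fo^\times$. It is self-adjoint and commutes with the unitary operators $\rho(h_\zeta)$. Averaging $\|B_y^*V\|^2$ over $y$, we find
\begin{align*}
\Bigl(\int_{D_j}\varphi\Bigr)^2&\le\iint_{D_j^2}\bigl|\langle Q_{\kappa(\zeta)-\kappa(\zeta')}\rho(h_\zeta h_{\zeta'}^{-1})V,V\rangle\bigr|\dd\zeta\dd\zeta'\\
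&\le\iint_{D_j^2}\bigl\langle|Q_{\kappa(\zeta)-\kappa(\zeta')}|V,V\bigr\rangle\dd\zeta\dd\zeta' .
\end{align*}
The operator $Q_t$ multiplies $V_\xi$ by the mean of $\xi(yt\beta)$. The submodule $\fo t\beta\subset\sA$ has $\max(1,p^l|t|)$ elements, and the characters of $\sA$ restrict to each of its characters equally often. The mean is $1$ for the trivial character, $-1/(p-1)$ for the $p-1$ characters of conductor $\p$, and zero otherwise. Since $\|V_\xi\|^2\le|\sA|^{-1}$, we conclude that
\[
\langle|Q_t|V,V\rangle\le2\min(1,p^{-l}/|t|).
\]

\emph{Step 4: the double integral.} For $\zeta,\zeta'\in D_j$ we have
\[
|\kappa(\zeta)-\kappa(\zeta')|=p^j\,|\zeta-\zeta'|\,|\zeta-1/\zeta'| .
\]
The larger of the last two factors is at least $|\zeta'-1/\zeta'|=p^{-j}|\zeta'+1|$. Thus
\[
|\kappa(\zeta)-\kappa(\zeta')|\ge|\zeta'+1|\min(|\zeta-\zeta'|,|\zeta-1/\zeta'|),
\]
and
\[
\Bigl(\int_{D_j}\varphi\Bigr)^2\le4\iint_{\fo^2}\min\Bigl(1,\frac{p^{-l}}{|st|}\Bigr)\dd s\dd t\ll(l+1)^2p^{-l}.
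\]
This is \eqref{goal-j}.
\end{proof}

\part{Endgame}

\section{The size of the main term}

Write $\Cc_v$ for the term of $\Cc$ at $v$. For finite $v$ and tempered $\Pi_v$, the $\vartheta$-temperedness of $\pi_v$ gives
\begin{equation}\label{Cv}
\Cc_v(\Pi_v)=\log C(\Pi_v\otimes\pi_v)+O(p^{\vartheta-1/2}\log p).
\end{equation}
For $v\mid\q$, both $\pi_v$ and the members of $\Fc(\rho_v)$ have vectors fixed by $K(\p^{O(k)})$. So $\Cc_v\ll k\log p$ on $\Fc(\rho_v)$. The integrals of $\Hc_S$ and $\Hc_S|\Cc_S|$ converge, by the proof of Lemma \ref{lem-MT}. From \eqref{Li} and \eqref{z-size} we obtain, for $L\ll N(\q)$,
\begin{equation}\label{MT-bounds}
\MT(f)\ll\m N(\q)^\epsilon,\qquad\MT(z*f)-\MT(f)\ll\m N(\q)^\epsilon L^{-1/2}.
\end{equation}
For the second bound we compute both terms with $T\cup\{\fl\}$. The weights then differ by the factor $z(\Pi)^2$.

\begin{lem}\label{lem-lower}
Let $\pi$ be fixed and unramified at $\q$, and let $\int\Hc_S\dd\mu_S>0$. Then $\MT(f)\gg\m N(\q)^{-\epsilon}$ for large $N(\q)$.
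\end{lem}

\begin{proof}
We claim that for $v\mid\q$
\begin{equation}\label{mean}
\m_v^{-1}\int\Hc_v\Cc_v\dd\mu_v\ge nk\log p-O(p^{\vartheta-1/2}\log p).
\end{equation}
For Hecke type, the unramified computation gives
\[
I_v^+(s)=f_v(1)L_v(1+s,\pi\otimes\tilde\pi),\qquad I_v^-(s)=f_v(1)p^{-nks}L_v(1-s,\pi\otimes\tilde\pi),
\]
as in \cite[\S13]{JN}. The integral in \eqref{mean} is the derivative of $I_v^+-I_v^-$ at $0$, and the claim follows.

For Howe type, the representations of conductor exponent at most $k-i$ have Plancherel measure at most $[G(\fo):K_0(\p^{k-i})]\ll p^{n(k-i)}$. By \eqref{size} they form a proportion $O(p^{-ni-1})$ of $\Fc(\rho)$. So the mean conductor exponent is at least $k-O(1/p)$. Since $C(\Pi_v\otimes\pi_v)=C(\Pi_v)^n$, the claim follows from \eqref{Cv}.

The errors in \eqref{mean} add up to $o(\log N(\q))$. Removing the Euler factors at $\q$ from the fixed function $L^S(s,\pi\otimes\tilde\pi)$ shows that $R_0/R=o(\log N(\q))$ and $R\gg N(\q)^{-\epsilon}$. Hence $\MT(f)\gg\m R\log N(\q)$.
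\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The properties of $\Hc$ are in Lemma \ref{lem-mass}, and the lower bound is Lemma \ref{lem-lower}. Propositions \ref{prop-RTF} and \ref{prop-off} give
\[
\M(z*f)=\MT(z*f)+O\bigl(L^B\m N(\q)^{-1/4+\epsilon}\bigr).
\]
Under \eqref{cond-E} we have $z=1$ and $L=1$, so this is \eqref{main-formula} with any $\delta<1/4$. If moreover all places are of Hecke type, the second part of Proposition \ref{prop-off} allows any $\delta$.

In general, choose $\fl\notin T$ with $L\asymp N(\q)^{1/(8B)}$. The integrand of $\M(f)$ is non-negative, so \eqref{z-size} gives $\M(f)=\M(z*f)(1+O(L^{-1/2}))$. With \eqref{MT-bounds} we obtain
\[
\M(f)=\MT(f)+O\bigl(\m N(\q)^\epsilon(L^{-1/2}+N(\q)^{-1/8})\bigr).
\]
This is \eqref{main-formula} with any $\delta<1/(16B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sc}]
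Take the data of Lemma \ref{lem-carayol}. Then $\Hc_\q$ is the indicator function of $\sigma$. So only cuspidal $\Pi$ contribute, and \eqref{cond-E} holds. By \S\ref{sec:plancherel}, $\m=d(\sigma)\zeta_\q(1)\cdots\zeta_\q(n)$. As $\sigma_v$ is supercuspidal and of larger rank than $\pi_v$, we have $L(s,\sigma_v\otimes\pi_v)=1$. Hence $L^T(s,\Pi\otimes\pi)=L^S(s,\Pi\otimes\pi)$ and $\Cc_\q=\log C(\sigma\otimes\pi_\q)$. By \eqref{harmonic}, up to a constant depending on $F$, $n$ and $S$,
\[
\ell^T(\Pi)=\frac{\zeta_\q(n+1)}{L_\q(1,\sigma\otimes\tilde\sigma)}\,L^S(1,\Pi,\Ad).
\]
We multiply \eqref{main-formula} by the first factor on the right, which turns $\m$ into $D(\sigma)$. This gives the theorem, where $A_S$ and $B_S$ are the same positive multiple of
\[
\int\Hc_S\dd\mu_S\qquad\text{and}\qquad\int\Hc_S\bigl(\Cc_S+n(n+1)\log\Delta\bigr)\dd\mu_S .\qedhere
\]
\end{proof}

\end{document}
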